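\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\tO}{\widetilde O}
\newcommand{\nd}[1]{\langle #1\rangle}

\title{The Exponent of Single-Source Replacement Paths\\ in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The single-source replacement paths problem (SSRP) asks for the distance from a source to every vertex under every single failure. On unweighted undirected graphs, the best known running times are $\tO(n^\omega)$ [Grandoni, V.~Williams; FOCS'12] and $\tO(m\sqrt n+n^2)$ [Chechik, Cohen; SODA'19]. Thus on dense graphs no algorithm was known to be faster than computing all-pairs shortest paths.

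We determine the exponent of this problem. Up to logarithmic factors, SSRP on unweighted undirected graphs can be solved in time $n^\gamma$ if and only if a $\sqrt n\times n$ and an $n\times n$ Boolean matrix can be multiplied in time $n^\gamma$. This gives a deterministic $O(n^{2.043})$ time algorithm for both edge and vertex failures. With the recently announced bound $\omega(1,\frac12,1)=2$, the time is $n^{2+o(1)}$, which almost matches the size of the output.

For integer weights in $[1,W]$ we obtain $O(W^{1.329}n^{2.043})$ time, or $W^{5/4}n^{2+o(1)}$ with the announced bounds. The previous bound was $\tO(Wn^\omega)$.

Our main tool is a bound for low-diameter clusters that resembles the no-shortcut argument of [Alokhina, v.d.Brand; SODA'24] and remains valid when the searches for many different failures are merged into one.
\end{abstract}

\section{Introduction}

In the single-source replacement paths problem (SSRP), we are given a graph $G=(V,E)$ with $n$ vertices, $m$ edges and a source $s$. We must compute $\dist_{G-f}(s,t)$ for every target $t$ and every failing edge or vertex $f$. Only failures on a shortest path tree matter, so there are $O(n^2)$ values to report. The problem and its variants have been studied in a long line of work \cite{GV12,PP13,CC19,CM20,GJM20,GPVX21,BCFS21,DG22,NV26,HI26}. This paper is about undirected graphs.

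Two bounds are known for unweighted graphs. Grandoni and V.~Williams \cite{GV12} gave an $\tO(n^\omega)$ time algorithm, which matches Seidel's bound for all-pairs shortest paths \cite{Sei95}. Chechik and Cohen \cite{CC19} gave a combinatorial $\tO(m\sqrt n+n^2)$ time algorithm, and a conditional lower bound showing that combinatorial algorithms cannot do polynomially better. This leaves open where between $n^2$ and $n^\omega$ the complexity lies once fast matrix multiplication is allowed.

We close this gap. The exponent of SSRP is that of a Boolean matrix product with only $\sqrt n$ rows.

\subsection{Our Results and Comparison to Previous Work}

Let $\omega(\sigma)$ be the exponent of multiplying an $n^\sigma\times n$ matrix by an $n\times n$ matrix, so $\omega=\omega(1)$. Alman et al.~\cite{ADV25} proved $\omega(1/2)\le2.042776$ and $\omega\le2.371339$. Recent preprints announce $\omega\le9/4$ \cite{Ope26} and $\omega(1/2)=2$ (see \cite{EZ26}, where the latter bound is used). Our proofs do not depend on these values. Table~\ref{tbl} evaluates the running times under both sets of bounds.

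\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Ref. & Time & With \cite{ADV25} & With announced bounds\\
\hline\hline
\multicolumn{4}{|c|}{unweighted}\\ \hline
\cite{CC19,BCFS21} & $m\sqrt n+n^2$ & $n^{2.5}$ & $n^{2.5}$\\ \hline
\cite{GV12,BCFS21} & $n^\omega$ & $n^{2.372}$ & $n^{2.25}$\\ \hline
Thm~\ref{thm:main} & $n^{\omega(1/2)}$ & $n^{2.043}$ & $n^{2}$\\ \hline
\multicolumn{4}{|c|}{integer weights in $[1,W]$, $W=n^\mu$}\\ \hline
\cite{GV12,BCFS21} & $Wn^\omega$ & $Wn^{2.372}$ & $Wn^{2.25}$\\ \hline
Thm~\ref{thm:weighted} & $Wn^{\omega((1+\mu)/2)}$ & $W^{1.329}n^{2.043}$ & $W^{1.25}n^{2}$\\ \hline
\end{tabular}
\caption{SSRP on undirected graphs, omitting $n^{o(1)}$ factors. The last two columns are for dense graphs.}
\label{tbl}
\end{table}

\paragraph{Unweighted Graphs}
Every result below holds for edge failures and for vertex failures.

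\begin{theorem}[Unweighted]\label{thm:main}
There is a deterministic algorithm that solves SSRP on unweighted undirected graphs in $n^{\omega(1/2)+o(1)}$ time.
\end{theorem}

Even with the older bound on $\omega(1/2)$, this is faster than the algorithm of \cite{GV12} with $\omega\le 9/4$. The dependence on matrix multiplication cannot be improved.

\begin{theorem}[Equivalence]\label{thm:equiv}
Let $\gamma\ge2$. SSRP on unweighted undirected graphs can be solved in $\tO(n^\gamma)$ time if and only if the Boolean product of a $\lceil\sqrt n\rceil\times n$ matrix and an $n\times n$ matrix can be computed in $\tO(n^\gamma)$ time.
\end{theorem}

The new direction is the algorithm. The other direction follows the lower bound construction of \cite{CC19}, and we include a proof for completeness.

In the time of Theorem~\ref{thm:main} we can also build a subgraph with $O(n^{3/2})$ edges that preserves all replacement distances (Corollary~\ref{cor:ftbfs}). Such fault-tolerant BFS structures were introduced by Parter and Peleg \cite{PP13}, who showed that this size is optimal.

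\paragraph{Small Integer Weights}

\begin{theorem}[Small Weights]\label{thm:weighted}
Let $0\le\mu\le1$ and $W=n^\mu$. There is a deterministic algorithm that solves SSRP on undirected graphs with integer weights in $[1,W]$ in $Wn^{\omega((1+\mu)/2)+o(1)}$ time.
\end{theorem}

Under either set of bounds, this is polynomially faster than $Wn^\omega$ for every $\mu<1$.

\paragraph{Reduction from Replacement Paths to Matrix Products}
Alokhina and v.d.Brand \cite{AB24} recover a shortest path from a dynamic distance oracle. They cut the path into segments and search each segment only among its \emph{plausible} vertices. A single plausible set can be huge. However, a vertex that is plausible for many segments of similar length would yield a shortcut, so the sets have near-linear total size.

A similar bound holds for low-diameter clusters, and we state it in the terminology of \cite{AB24}. In a shortest path search, a cluster is plausible for only $O(\log n)$ segments of the distance range, so its edges can be relaxed by $O(\log n)$ vector-matrix products. For SSRP there is one search per failure, which is too many. We merge them into $O(\sqrt n)$ searches. The labels of a merged search are distances in many different graphs, and our main lemma (Lemma~\ref{lem:noshortcut}) shows that the bound on segments holds for them nonetheless.

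\paragraph{Other Related Work and Open Problems}
The closest algorithmic result is by Saha, Xu and Ye \cite{SXY26}. They use a graph decomposition to compute distances from $n^\sigma$ sources in an unweighted undirected graph in $n^{\omega(\sigma)+o(1)}$ time. Our warm-up in Section~\ref{sec:warmup} derives their bound again, and we do not claim it as new. We need a more flexible statement, because each of our searches runs in a different directed auxiliary graph.

The distinction between failures near to and far from the target, and the use of auxiliary graphs on failure--target pairs, come from combinatorial SSRP algorithms \cite{CC19,GJM20,HI26}. We use thin BFS layers in place of random hitting sets; see \cite{HT26} for layer-based hitting sets in replacement path algorithms. The previous bounds were derandomized in \cite{BCFS21}, and \cite{DG22} removes the $n^2$ term when the output is an oracle. Nogler and V.~Williams \cite{NV26} reduce undirected dual-fault replacement paths to SSRP.

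Both previous bounds also hold for directed graphs \cite{GV12,CM20}, whereas our clusters need undirected edges. We do not settle the directed case. We also do not know whether the dependence on $W$ in Theorem~\ref{thm:weighted} is optimal.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:outline} explains the algorithm on unweighted graphs. Section~\ref{sec:reduction} proves a blackbox reduction from SSRP to thin min-plus products. Section~\ref{sec:apply} derives the upper bounds from it. Section~\ref{sec:lower} gives the converse reduction.

\subsection{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $\tO$ hides $\operatorname{polylog}n$ factors. The graph $G$ is undirected, with integer edge lengths $\len(u,v)\in[1,W]$ and $W\le n$. We may assume that it is connected.

\paragraph{Graph notations.}
The \emph{depth} of $v$ is $\delta(v)=\dist_G(s,v)$. The depths of adjacent vertices differ by at most $W$. We fix a shortest path tree $T$ rooted at $s$. We write $p(v)$ for the parent of $v$, and $T_v$ for the set of descendants of $v$, including $v$. The ancestors of a vertex have distinct depths. We write $G^j$ for the subgraph induced by the vertices of depth at least $j$.

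\paragraph{Failures.}
The two kinds of failure are handled by separate runs of the same algorithm. For $v\ne s$ define
\[
(G_v,A_v)=\begin{cases}
(G-\{p(v),v\},\ T_v)&\text{for edge failures,}\\
(G-v,\ T_v\setminus\{v\})&\text{for vertex failures,}
\end{cases}
\]
where $\{p(v),v\}$ is the tree edge above $v$. In both cases, every subgraph of $G$ that avoids $v$ is a subgraph of $G_v$. Let $D(v,t)=\dist_{G_v}(s,t)$. Then
\begin{equation}\label{eq:basic}
D(v,t)\ge\delta(t),\qquad\text{with equality if }t\notin T_v.
\end{equation}
The failure of an edge outside $T$ changes no distance from $s$. So it suffices to compute $D(v,t)$ for $v\neq s$ and $t\in A_v$. We call such a $(v,t)$ a \emph{pair}, and $\delta(t)-\delta(v)$ its \emph{gap}.

\paragraph{Ball growing.}
We use the following standard decomposition, which goes back to Awerbuch \cite{Awe85}. Appendix~\ref{app} contains a proof.

\begin{lemma}\label{lem:ball}
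The edges of an undirected graph on $n'\le n$ vertices can be partitioned in linear time into subgraphs $C$ with $\sum_C|V(C)|\le2n'$. Each $C$ has a center that reaches every vertex of $C$ by at most $\kappa:=\lfloor\log n\rfloor+1$ edges of $C$.
\end{lemma}

\section{Technical Outline}\label{sec:outline}

In this section $G$ is unweighted.

\subsection{Warm-up: Many Searches without Failures}\label{sec:warmup}

Suppose we want to run BFS from $q=\sqrt n$ sources. Partition the edges into clusters by Lemma~\ref{lem:ball}. Call a cluster plausible for a BFS layer if it contains a vertex of that layer. Relaxing the edges of the cluster for this layer is one Boolean vector-matrix product.

A cluster cannot be plausible for two layers that are more than $2\kappa$ apart, as the route through its center would be a shortcut. So each search requests only $O(\log n)$ products from each cluster.

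Different searches reach the clusters in different orders. We therefore pause a search whenever it makes a request. The cluster sizes sum to $O(n)$, so some cluster, say with $c$ vertices, has $\Omega(qc/n)$ searches waiting for it. We serve these with one matrix product, which has about $c/\sqrt n\le\sqrt c$ rows. The cluster is served $\tO(n/c)$ times. Hence the total time is about $\sum_C(n/c)\,c^{\omega(1/2)}=O(n^{\omega(1/2)})$.

\subsection{Searches with Failures}

Let $L\approx\sqrt n$. A pair is \emph{far} if its gap is at least $2L$, and \emph{near} otherwise.

\paragraph{Far pairs.}
If $(v,t)$ has gap $g$, then some BFS layer between $v$ and $t$ has $O(n/g)$ vertices. After its last visit to this layer, the replacement path stays below it and cannot meet the failure. So $D(v,t)$ is a minimum of $O(n/g)$ terms. Summing over $g$ gives $O(n\log n)$ terms per target. The layers can be chosen to have $O(\sqrt n)$ vertices in total, and the searches from these vertices are run as in the warm-up.

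\paragraph{Near pairs.}
Every target is in $O(L)$ near pairs, and each of them has to inspect all edges at the target. This takes $O(m\sqrt n)$ time if done directly.

The warm-up does not apply yet. There are $n-1$ searches, one for each failure, and a large cluster can meet the subtrees $T_v$ of very many of them. We therefore merge all searches whose failures have the same depth modulo $4L$. In a merged search, each vertex $t$ is responsible for at most one nearby failure $v$, and its label is $D(v,t)$. Three things must be checked.

First, a matrix product also relaxes edges $\{u,t\}$ whose ends are responsible for different failures. This does no harm. In that case $u\notin T_v$, so $D(v,u)=\delta(u)$, and the label of $u$ is at least this large.

Second, a failure inside a cluster can destroy its low diameter. But a cluster spans only $O(\log n)$ depths, so this affects only $O(\log n)$ merged searches. They can afford to scan its edges one by one.

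Third, the labels in any other cluster must lie in a short interval. If the cluster is inside one subtree $T_v$, the warm-up argument applies in $G_v$. Otherwise, for each relevant failure $v$ it contains a vertex outside $T_v$. This vertex is unaffected by the failure and provides a shortcut to the entire cluster. Then all labels are within $O(\log n)$ of the depth of the cluster, whichever failure they belong to.

\section{Replacement Paths on Weighted Graphs}\label{sec:reduction}

The min-plus product of $X$ and $Y$ has entries $\min_k(X_{ik}+Y_{kj})$. This section proves the following reduction.

\begin{theorem}\label{thm:blackbox}
Suppose that the min-plus product of a matrix with at most $b$ rows and $c$ columns and a $c\times c$ matrix, with entries in $\{0,\dots,W,\infty\}$, can be computed in time $P(b,c)\ge c^2$. Let
\[
\Phi=\max_{1\le c\le n}\frac{P\big(\lceil c\sqrt{W/n}\,\rceil,\,c\big)}{c^2}.
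\]
Then SSRP on undirected graphs with integer weights in $[1,W]$ can be solved in $\tO(Wn^2+\Phi n^2)$ time. The reduction is deterministic. For $W=1$ it only needs Boolean products.
\end{theorem}

Section~\ref{sec:aux} expresses all values $D(v,t)$ as distances in few auxiliary graphs. Section~\ref{sec:plausible} proves the no-shortcut property for these graphs. Section~\ref{sec:blackbox} uses it to search all of them together.

Throughout, $M$ is the smallest power of two with $M\ge W$, and $L$ is the smallest power of two with $L\ge\max\{M,\sqrt{Mn}\}$. Thus $M$ divides $L$, and $L=O(\sqrt{Wn})$. A pair is \emph{near} if its gap is less than $2L$, and \emph{far} otherwise.

\subsection{Auxiliary Graphs}\label{sec:aux}

\begin{definition}\label{def:sep}
A \emph{dyadic interval} is a set of integers $I=[a\ell,(a+1)\ell)\subseteq[0,nM)$, where $a$ is an integer and $\ell\ge L$ is a power of two. Split $I$ into $\ell/M$ windows $[j,j+M)$. Let $[j_I,j_I+M)$ be a window that contains the depths of the fewest vertices, and let $S_I$ be the set of these vertices.

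For a far pair $(v,t)$ with gap $g$, let $I(v,t)$ be a dyadic interval of length more than $g/4$ that lies strictly between $\delta(v)$ and $\delta(t)$.
\end{definition}

To see that $I(v,t)$ exists, let $\ell$ be the largest power of two with $\ell\le g/2$. Then $\ell\ge L$ and $\ell>g/4$. The $g-1\ge2\ell-1$ integers between the two depths contain an aligned interval of length $\ell$.

The dyadic intervals of one length $\ell$ are disjoint, so their sets $S_I$ have total size at most $nM/\ell$. Hence
\begin{equation}\label{eq:sep}
|S_{I(v,t)}|\le\frac{4nM}{g}\qquad\text{and}\qquad\sum_I|S_I|\le\frac{2nM}{L}\le2L .
\end{equation}

\begin{lemma}\label{lem:far}
Let $(v,t)$ be a far pair, $I=I(v,t)$ and $j=j_I$. Then $v,t\notin S_I$ and
\[
D(v,t)=\min_{h\in S_I}\big(D(v,h)+\dist_{G^j}(h,t)\big).
\]
\end{lemma}

\begin{proof}
We have $\delta(v)<j$ and $\delta(t)\ge j+M$, which gives the first claim. In particular $G^j$ avoids $v$ and is a subgraph of $G_v$. So $D(v,t)$ is at most the minimum.

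Conversely, suppose $D(v,t)$ is finite and take a shortest $st$-path in $G_v$. Let $h$ be its last vertex of depth less than $j+M$. Such a vertex exists because $\delta(s)=0$, and it is not $t$. Its successor has depth at least $j+M$, so $\delta(h)\ge j$. Thus $h\in S_I$, and the subpath from $h$ to $t$ lies in $G^j$.
\end{proof}

For near pairs we need the cost of entering the subtree directly at the target:
\[
e(v,t)=\min\{\delta(u)+\len(u,t)\ :\ \{u,t\}\in E(G_v),\ u\notin T_v\}.
\]

\begin{lemma}\label{lem:entry}
The values $e(v,t)$ and minimizing vertices $u$ can be computed for all pairs in $O(n^2)$ time.
\end{lemma}

The proof is routine and is given in Appendix~\ref{app}. We now define one graph for each residue $r$ modulo $4L$.

\begin{definition}\label{def:H}
The nodes of $H_r$ are a source $z$ and all pairs $(v,t)$ with $\delta(v)\equiv r\pmod{4L}$.

Let $U_r$ be the set of vertices $t$ for which $H_r$ has a node $(v,t)$ of gap less than $3L$. This node is unique. We denote it by $\nd t$ and call $v$ the \emph{owner} of $t$. Let $U'_r\subseteq U_r$ be the set of those $t$ for which $\nd t$ is near.

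The arcs of $H_r$ are as follows, where arcs of infinite length are omitted.
\begin{enumerate}
\item[(a)] For each near node $(v,t)$, an arc $z\to(v,t)$ of length $e(v,t)$.
\item[(b)] For each far node $(v,t)$ and each $h\in S_I$, where $I=I(v,t)$ and $j=j_I$: an arc $(v,h)\to(v,t)$ of length $\dist_{G^j}(h,t)$ if $h\in T_v$, and an arc $z\to(v,t)$ of length $\delta(h)+\dist_{G^j}(h,t)$ otherwise.
\item[(c)] For each $u\in U_r$ and $t\in U'_r$ with $\{u,t\}\in E$, an arc $\nd u\to\nd t$ of length $\len(u,t)$.
\end{enumerate}
\end{definition}

All lengths are positive. The arcs of type (c) are present even when $u$ and $t$ have different owners. They therefore form a submatrix of the adjacency matrix of $G$, which is what lets different graphs $H_r$ share a matrix product.

\begin{lemma}\label{lem:cross}
Let $\nd u\to\nd t$ be an arc of type (c), and let $v$ be the owner of $t$. Then $\{u,t\}$ is an edge of $G_v$. Moreover, either $v$ is the owner of $u$, or $u\notin T_v$.
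\end{lemma}

\begin{proof}
Every $x\in U_r$ satisfies $(\delta(x)-r)\bmod4L<3L$. For $x=p(v)$ this remainder is at least $4L-M\ge3L$, so $p(v)\notin U_r$. For vertex failures we also have $v\notin U_r$, since the only possible owner of $v$ is $v$ itself and $(v,v)$ is not a pair. As $u,t\in U_r$, the edge $\{u,t\}$ survives in both cases.

If $u\in T_v$, it follows that $(v,u)$ is a pair. Its gap is less than $2L+M\le3L$, so $v$ is the owner of $u$.
\end{proof}

\begin{lemma}\label{lem:correct}
For every node $(v,t)$ of $H_r$ we have $\dist_{H_r}(z,(v,t))=D(v,t)$.
\end{lemma}

\begin{proof}
Set $D(z)=0$. We first show that every arc $x\to y$ of length $\lambda$ satisfies $D(y)\le D(x)+\lambda$. For type (a) this follows from \eqref{eq:basic}. For type (b) it follows from \eqref{eq:basic} and Lemma~\ref{lem:far}.

Now let $(v',u)\to(v,t)$ be of type (c). By Lemma~\ref{lem:cross}, $D(v,t)\le D(v,u)+\len(u,t)$. By the same lemma, either $v'=v$, or $D(v,u)=\delta(u)\le D(v',u)$. This proves the inequality. Consequently, no distance in $H_r$ is smaller than the corresponding value of $D$.

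For the other direction we show that each node $(v,t)$ with finite $D(v,t)$ has an incoming arc for which equality holds. Lengths are positive, so the lemma then follows by induction on $D(v,t)$.

For a far node, Lemma~\ref{lem:far} provides the arc. For a near node, let $\{u,t\}$ be the last edge of a shortest $st$-path in $G_v$. If $u\notin T_v$, then $e(v,t)=D(v,t)$ and we take the arc of type (a). If $u\in T_v$, then $(v,u)$ is a pair of gap less than $3L$. So $\nd u=(v,u)$, and we take the arc $\nd u\to\nd t$.
\end{proof}

\begin{lemma}\label{lem:size}
The graphs $H_r$ together have $\tO(Wn^2)$ nodes and arcs of types (a) and (b).
\end{lemma}

\begin{proof}
Each pair is a node of exactly one $H_r$. So there are $O(n^2)$ nodes and arcs of type (a). The pairs with a fixed target have distinct gaps $g<nM$. By \eqref{eq:sep}, they receive at most $\sum_{g=1}^{nM}4nM/g=O(Wn\log n)$ arcs of type (b).
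\end{proof}

\subsection{Plausible Clusters}\label{sec:plausible}

Let $0=j_0<j_1<\cdots$ consist of $0$ and the distinct values $j_I$. These are multiples of $M$. They divide the depths into \emph{slabs} $[j_i,j_{i+1})$, the last of which is unbounded. We group the edges of $G$ by the slab that contains the smaller depth of their two ends, and by the power of two $w$ for which their length lies in $[w,2w)$. We apply Lemma~\ref{lem:ball} to each group and call the resulting subgraphs \emph{clusters}.

For a cluster $C$, let $n_C=|V(C)|$, let $o_C$ be its center, and let $w_C$ be the value $w$ of its group. Inside $C$, every vertex is at distance at most
\[
\rho_C:=2\kappa w_C
\]
from $o_C$.

For an edge at $u$, the smaller depth lies in $[\delta(u)-M,\delta(u)]$, and this range meets at most two slabs. So $u$ occurs in at most $2(\log M+1)$ groups, and
\begin{equation}\label{eq:Z}
\sum_Cn_C\le Z:=4n(\log M+1).
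\end{equation}

\begin{definition}\label{def:search}
A \emph{search} is a directed graph with a source and positive integer arc lengths, described by
\begin{itemize}
\item a list of nodes and a list of \emph{explicit} arcs,
\item sets $U'\subseteq U\subseteq V$ and a distinct node $\nd u$ for each $u\in U$, and
\item a set $\mathcal C$ of clusters.
\end{itemize}
For each $C\in\mathcal C$ and each edge $\{u,t\}$ of $C$ with $u\in U$ and $t\in U'$, it has an \emph{implicit} arc $\nd u\to\nd t$ of length $\len(u,t)$. To \emph{solve} a search is to compute all distances from its source.

The \emph{segments} of $C$ are the intervals $[aw_C,(a+1)w_C)$ for integers $a$. The cluster $C$ is \emph{plausible} for a segment if the segment contains the distance of $\nd u$ for some $u\in V(C)\cap U$.
\end{definition}

We use two families of searches.

\paragraph{Separator searches.}
For each dyadic interval $I$ and each $h\in S_I$, we search $G^{j_I}$ from $h$. Here $U=U'=V(G^{j_I})$, $\nd u=u$, and there are no explicit arcs. The set $\mathcal C$ consists of the clusters whose slab starts at depth $j_I$ or later. Since $j_I$ is a slab boundary, these clusters contain exactly the edges of $G^{j_I}$. By \eqref{eq:sep} there are at most $2L$ separator searches.

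\paragraph{Failure searches.}
For each residue $r$, we search $H_r$ from $z$, with $U=U_r$ and $U'=U'_r$. Call a cluster $C$ \emph{critical} for $r$ if the interval
\[
J_C=[\delta(o_C)-\rho_C,\ \delta(o_C)+\rho_C]
\]
contains an integer congruent to $r$ modulo $4L$. The set $\mathcal C$ consists of the clusters that are not critical. The explicit arcs are those of types (a) and (b), and those of type (c) that come from critical clusters.

A cluster is critical for at most $2\rho_C+1=O(W\log n)$ residues, and the clusters are edge-disjoint. Together with Lemma~\ref{lem:size}, this shows that the $4L$ failure searches have $\tO(Wn^2)$ nodes and explicit arcs in total.

\begin{lemma}[No shortcuts]\label{lem:noshortcut}
In every separator search and every failure search, each $C\in\mathcal C$ is plausible for at most $K:=8\kappa+1$ segments.
\end{lemma}

\begin{proof}
It suffices to show that the finite distances of the nodes $\nd u$, for $u\in V(C)\cap U$, lie in an interval of length $4\rho_C=8\kappa w_C$.

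In a separator search, $C$ is a subgraph of the undirected graph being searched. So the distances of its vertices are all infinite or differ by at most $2\rho_C$.

Consider the failure search for $r$. By Lemma~\ref{lem:correct}, the distance of $\nd u=(v,u)$ is $D(v,u)$. All vertices of $C$ have their depth in $J_C$, and $J_C$ contains no integer congruent to $r$. This has two consequences.
\begin{itemize}
\item $C$ avoids every $v\neq s$ with $\delta(v)\equiv r$. So $C$ is a subgraph of $G_v$ for all these $v$.
\item The owners of the vertices in $V(C)\cap U_r$ all have the same depth, namely the largest integer below $J_C$ that is congruent to $r$. So distinct owners have disjoint subtrees.
\end{itemize}
Suppose that $V(C)\subseteq T_v$ for one of these owners $v$. Then $v$ is the only owner. Since $C$ is a subgraph of $G_v$, the values $D(v,u)$ are all infinite or differ by at most $2\rho_C$.

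Otherwise, let $u\in V(C)\cap U_r$ have owner $v$, and choose $x\in V(C)\setminus T_v$. By \eqref{eq:basic} we have $D(v,x)=\delta(x)$. The cluster contains an $xu$-path of length at most $2\rho_C$, and this path lies in $G_v$. Therefore
\[
\delta(o_C)-\rho_C\ \le\ \delta(u)\ \le\ D(v,u)\ \le\ \delta(x)+2\rho_C\ \le\ \delta(o_C)+3\rho_C .
\]
The outer bounds depend on neither $u$ nor $v$.
\end{proof}

\subsection{Blackbox Reduction}\label{sec:blackbox}

\begin{lemma}\label{lem:batch}
Consider at most $4L$ searches, with $R$ nodes and explicit arcs in total. Suppose that in each of them every $C\in\mathcal C$ is plausible for at most $K$ segments. Then all of them can be solved in $\tO(R+\Phi n^2)$ time. For $W=1$ only Boolean products are needed.
\end{lemma}

\begin{proof}
For each cluster $C$, let $Y_C$ be the $n_C\times n_C$ matrix of its edge lengths, with $\infty$ for non-edges. By \eqref{eq:Z}, these matrices can be written down in $O(nZ)$ time.

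Each search runs Dijkstra's algorithm, but postpones the relaxation of implicit arcs. Its priority queue holds nodes, keyed by their tentative labels, and \emph{requests} $(C,a)$, keyed by $(a+1)w_C$. It repeatedly extracts an item of minimum key.
\begin{enumerate}
\item If the item is a node, it is settled and its explicit arcs are relaxed. If the node is $\nd u$, with label $y_u$, then for each $C\in\mathcal C$ containing $u$ we store $u$ in the request $(C,\lfloor y_u/w_C\rfloor)$. The request is created if it does not exist.
\item If the item is a request $(C,a)$, we form the row vector $x$ with $x_u=y_u-aw_C$ for the stored vertices $u$, and $x_u=\infty$ elsewhere. We obtain the min-plus product $x'$ of $x$ and $Y_C$. For each $t\in V(C)\cap U'$, we lower the tentative label of $\nd t$ to $aw_C+x'_t$ if this is smaller.
\end{enumerate}
Step 2 relaxes exactly the implicit arcs of $C$ that leave the stored vertices. The finite entries of $x$ and $Y_C$ lie in $[0,W]$. For $W=1$ they are all $0$ in $x$ and all $1$ in $Y_C$, so the product is Boolean.

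\paragraph{Correctness.}
Tentative labels are lengths of walks from the source. Assume that all settled labels are correct, and let $\beta$ be an unsettled node at finite distance $d$. On a shortest path to $\beta$, take the first arc that leads from a settled node to an unsettled one.

If this arc has been relaxed, its head is in the queue with key at most $d$. If not, it is an implicit arc $\nd u\to\nd t$ of some cluster $C$, and $u$ is stored in a pending request. The key of this request is at most $y_u+w_C\le y_u+\len(u,t)\le d$.

In both cases the queue contains an item of key at most $d$. So the search does not stop before $\beta$ is settled, and $\beta$ is not settled with a label larger than $d$.

\paragraph{Number of requests.}
The extracted keys never decrease. Indeed, step 1 only creates keys larger than the current one. Step 2 only creates keys of at least $aw_C+w_C$, because all edges of $C$ have length at least $w_C$. Hence a request $(C,a)$ is never created again after its extraction.

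It is created only if $C$ is plausible for the segment $[aw_C,(a+1)w_C)$. So each search makes at most $K$ requests to each cluster. Apart from the products, the total time is therefore $\tO(R+LKZ+nZ)=\tO(R+n^2)$.

\paragraph{Scheduling.}
We run every search until it finishes or needs the product in step 2. Let $q$ be the number of unfinished searches. Each of them waits for one cluster. By \eqref{eq:Z}, some cluster $C$ has at least $\lceil qn_C/Z\rceil$ waiting searches. We find one by keeping the clusters in a heap, ordered by the number of waiting searches divided by $n_C$.

We stack the vectors of exactly $\lceil qn_C/Z\rceil$ of these searches and multiply the resulting matrix by $Y_C$. Then we resume these searches until they finish or wait again, and repeat.

\paragraph{Complexity.}
Since $q\le4L=O(\sqrt{Wn})$ and $Z\ge n$, a batch has $O(\lceil n_C\sqrt{W/n}\,\rceil)$ rows. So it takes $O(\Phi n_C^2)$ time.

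Let phase $i$ be the period in which $2^{i-1}<q\le2^i$. There are $O(\log n)$ phases. In phase $i$, at most $2^iK$ requests to $C$ are served, and every batch for $C$ serves more than $2^{i-1}n_C/Z$ of them. So the phase has at most $2KZ/n_C$ batches for $C$. By \eqref{eq:Z}, all products together take time
\[
O\Big(\log n\cdot\sum_C\frac{KZ}{n_C}\cdot\Phi n_C^2\Big)=O(KZ^2\Phi\log n)=\tO(\Phi n^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blackbox}]
We compute $T$, the sets $S_I$, the clusters and the values $e(v,t)$ in $\tO(n^2)$ time. By Lemmas~\ref{lem:noshortcut} and~\ref{lem:batch}, we can solve the separator searches in $\tO(\Phi n^2)$ time. This yields the lengths of all arcs of type (b).

Next we write down the failure searches, for which $R=\tO(Wn^2)$. By the same two lemmas, we can solve them in $\tO(Wn^2+\Phi n^2)$ time. Every pair is a node of some $H_r$, so by Lemma~\ref{lem:correct} we have computed all values $D(v,t)$.
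\end{proof}

\section{Applying the Blackbox Reduction}\label{sec:apply}

\subsection{Matrix Products}

We use the following known facts.

\begin{lemma}[\cite{AGM97,AN96,Zwi02}]\label{lem:mm}
Fix $0\le\sigma\le1$. The min-plus product of a $\lceil c^\sigma\rceil\times c$ matrix and a $c\times c$ matrix with entries in $\{0,\dots,W,\infty\}$ can be computed deterministically in $W\operatorname{polylog}(2W)\cdot c^{\omega(\sigma)+o(1)}$ time. For a Boolean product of this shape, a witness for every nonzero entry can be found deterministically in $c^{\omega(\sigma)+o(1)}$ time.
\end{lemma}

\subsection{Final Complexities}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:weighted}]
Let $W=n^\mu$ and $\sigma=(1+\mu)/2\le1$. For $c\le n$ we have
\[
c\sqrt{W/n}=c\,n^{\sigma-1}\le c^\sigma .
\]
Since $\omega(\sigma)\ge2$, Lemma~\ref{lem:mm} gives $\Phi\le Wn^{\omega(\sigma)-2+o(1)}$. By Theorem~\ref{thm:blackbox}, the running time is $Wn^{\omega(\sigma)+o(1)}$. Theorem~\ref{thm:main} is the case $\mu=0$.
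\end{proof}

The function $\omega(\sigma)$ is convex, so $\omega((1+\mu)/2)\le(1-\mu)\,\omega(1/2)+\mu\,\omega$. This gives the last row of Table~\ref{tbl}.

\begin{corollary}\label{cor:boolean}
Let $\gamma\ge2$. If the Boolean product of a $\lceil\sqrt n\rceil\times n$ matrix and an $n\times n$ matrix can be computed in $\tO(n^\gamma)$ time, then so can SSRP on unweighted undirected graphs.
\end{corollary}

\begin{proof}
For $W=1$ all products are Boolean, and $\lceil c/\sqrt n\rceil\le\lceil\sqrt c\rceil$. Hence $\Phi=\tO(n^{\gamma-2})$ in Theorem~\ref{thm:blackbox}. If the multiplication algorithm is randomized, we repeat each product $O(\log n)$ times and take entrywise majorities.
\end{proof}

\begin{corollary}\label{cor:ftbfs}
For an unweighted undirected graph, one can deterministically compute in $n^{\omega(1/2)+o(1)}$ time a subgraph $F$ with $O(n^{3/2})$ edges such that $\dist_{F-f}(s,t)=\dist_{G-f}(s,t)$ for every failure $f$ and every target $t$.
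\end{corollary}

\begin{proof}
We treat one kind of failure; for both kinds, take the union. Run the algorithm with witnesses, so that every node of every search knows the arc that gave it its final label. In each separator search these arcs form a shortest path tree.

Let $F$ consist of $T$, these at most $2L$ trees, and, for each near pair $(v,t)$ with finite $D(v,t)$, the edge $\{u,t\}$ that underlies its arc of type (a) or (c). Every target is in at most $2L$ near pairs, so $F$ has $O(nL)=O(n^{3/2})$ edges.

As $F$ contains $T$, we only have to consider pairs. We show by induction on $D(v,t)<\infty$ that $F\cap G_v$ contains an $st$-path of length $D(v,t)$.

If $(v,t)$ is far, its arc belongs to some $h\in S_I$. We reach $h$ along $T$ if $h\notin T_v$, and by induction otherwise. We continue along the tree of the separator search from $h$, which lies in $G_v$.

If $(v,t)$ is near, its edge $\{u,t\}$ lies in $G_v$, by the definition of $e(v,t)$ or by Lemma~\ref{lem:cross}. If $u\in T_v$, the arc starts at $(v,u)$ and we use induction. If $u\notin T_v$, then $\delta(u)+1\le D(v,t)$ by \eqref{eq:basic}, and we reach $u$ along $T$.
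\end{proof}

\section{Matrix Products from Replacement Paths}\label{sec:lower}

The next lemma and Corollary~\ref{cor:boolean} together prove Theorem~\ref{thm:equiv}. The construction follows \cite{PP13,CC19}.

\begin{lemma}
Let $q=\lceil\sqrt n\rceil$. The Boolean product of a $q\times n$ matrix $X$ and an $n\times n$ matrix $Y$ reduces in $O(n^2)$ time to SSRP on an unweighted undirected graph with $O(n)$ vertices. This holds for either kind of failure.
\end{lemma}

\begin{proof}
Take a path $s=p_0,p_1,\dots,p_{q+1}$. For $1\le i\le q$, attach to $p_i$ a new path with $2(q-i)+1$ edges, and call its other end $z_i$. Add vertices $a_1,\dots,a_n$ and $b_1,\dots,b_n$. Join $z_i$ to $a_k$ if $X_{ik}=1$, and join $a_k$ to $b_j$ if $Y_{kj}=1$. The graph has $O(q^2+n)=O(n)$ vertices. The route from $s$ to $z_i$ through $p_i$ has length $\lambda_i=2q-i+1$, which is strictly decreasing in $i$.

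Let the edge $\{p_i,p_{i+1}\}$ or the vertex $p_{i+1}$ fail. Every remaining simple path from $s$ to $b_j$ starts with the route to some $z_{i'}$ with $i'\le i$, and has at least two more edges. So its length is at least $\lambda_i+2$. Equality holds exactly if $i'=i$ and the path ends with $z_i,a_k,b_j$ for some $k$. Hence $(XY)_{ij}=1$ if and only if the replacement distance to $b_j$ is $\lambda_i+2$.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
While edges remain, pick a vertex $o$ that is not isolated. Let $B_i$ be the set of vertices within $i$ edges of $o$ in the remaining graph. Take the smallest $i\ge0$ with $|B_{i+1}|\le2|B_i|$. Then $|B_i|\ge2^i$, so $i+1\le\kappa$.

Let $C$ consist of all remaining edges with an end in $B_i$. Its vertex set is $B_{i+1}$, and it contains a BFS tree of $B_{i+1}$ rooted at $o$. We output $C$ with center $o$ and delete $B_i$.

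The deleted sets are disjoint and $|V(C)|\le2|B_i|$, which gives the size bound. Growing the ball only scans edges that are then deleted, so the total time is linear.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entry}]
Fix $t$, and let $s=v_0,v_1,\dots,v_k=t$ be its path in $T$. One traversal of $T$ finds, for every vertex $u$, the largest index $i(u)$ with $u\in T_{v_{i(u)}}$. Then $u\notin T_{v_i}$ if and only if $i(u)<i$.

For $0<i<k$, every edge $\{u,t\}$ with $u\notin T_{v_i}$ belongs to $G_{v_i}$. So $e(v_i,t)$ is the minimum of $\delta(u)+\len(u,t)$ over the neighbors $u$ of $t$ with $i(u)<i$. We bucket the neighbors by $i(u)$ and take prefix minima.

The pair $(t,t)$ exists only for edge failures. For it we scan the neighbors of $t$ directly and skip $p(t)$. Altogether this takes $O(n)$ time per target.
\end{proof}

\end{document}
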